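\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Qu}[Thm]{Question}
\DeclareMathOperator{\asdim}{asdim}
\newcommand{\AN}{\dim_{\mathrm{AN}}}
\newcommand{\dn}{^{\downarrow}}

\begin{document}
\title{Asymptotic dimension of small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated group with a classical $C(6)$, $C(4)$--$T(4)$ or $C(3)$--$T(6)$ presentation, finite or infinite, has asymptotic dimension at most three. For finite presentations, and for graphical $C(3)$--$T(6)$ presentations, the Assouad--Nagata dimension is at most two.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statements}
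A cover of a metric space $Z$ has \emph{$s$-multiplicity} at most $n+1$ if no closed ball of radius $s$ meets more than $n+1$ of its members. Following Gromov \cite{Gr}, one writes $\asdim Z\le n$ if for every $s>0$ there is such a cover by sets of diameter at most some $D(s)$. If $D(s)=cs$ will do, the \emph{Assouad--Nagata dimension} $\AN Z$ is at most $n$. This holds \emph{uniformly} over a class of spaces if one constant $c$ serves for all of them. We measure graphs and complexes on their vertex sets, where both dimensions are quasi-isometry invariants.

Our subject is small cancellation groups, for which we follow the terminology of \cite{LS}. Under the metric condition $C'(1/6)$, Sledd \cite{S} proved that $\AN G\le 2$ for every finitely generated $G$. On the other hand, graphical small cancellation groups can have infinite asymptotic dimension \cite{O}. For the non-metric conditions $C(6)$, $C(4)$--$T(4)$ and $C(3)$--$T(6)$, finiteness has been an open problem; see \cite{B2}. Blufstein, Chepoi, Gui and Osajda recently solved the $C(3)$--$T(6)$ case \cite{B2}, and proved property A for finitely presented $C(6)$ groups \cite{B1}. We solve all three cases, with no restriction on the number of relators or the lengths of pieces.

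\begin{Thm}\label{main}
Let $G=\langle S\mid R\rangle$ be a $C(6)$, $C(4)$--$T(4)$ or $C(3)$--$T(6)$ presentation with $S$ finite. Then $\asdim G\le 3$. If $R$ is finite as well, then $\AN G\le 2$.
\end{Thm}

In particular all these groups have property A \cite{HR}, and so embed coarsely in Hilbert space.

We may assume that every generator $s$ occurs in a relator. Otherwise add a generator $t$ and the relator $st$, which changes neither the group nor the conditions. A \emph{face} is a cycle in the Cayley graph labelled by a relator. The \emph{coned-off graph} $Q$ is the bipartite graph that joins each face to each of its vertices.

\begin{Thm}\label{coned}
The coned-off graph of a $C(6)$ or $C(4)$--$T(4)$ presentation has Assouad--Nagata dimension at most two, uniformly.
\end{Thm}

The same argument proves a conjecture from \cite{B2}. A systolic complex has \emph{almost flat intervals} if, for all $u,v$ and $k$, the vertices at distance $k$ from $u$ on geodesics from $u$ to $v$ span a path. Such a complex may be infinite dimensional.

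\begin{Thm}\label{flat}
Systolic complexes with almost flat intervals have Assouad--Nagata dimension at most two, uniformly. Hence $\AN G\le2$ for every group $G$ with a graphical $C(3)$--$T(6)$ presentation on finitely many generators.
\end{Thm}

The bound obtained in \cite{B2} for both statements is $676$, and two is conjectured there for the groups. The group $\mathbb Z^2$ shows that two is optimal in all three theorems. We do not know whether three is optimal in Theorem \ref{main}.

\subsection{Idea of proofs}
Fujiwara and Papasoglu \cite{FP} bound the dimension of a planar graph by cutting it into metric annuli around a base point. Geodesics to the base point force each annulus to be coarsely one-dimensional, and reassembling the annuli costs exactly one dimension \cite{JL}. We follow this plan for the coned-off graph, which need be neither planar nor locally finite.

In section 2 we replace planarity by four conditions on how one sphere is attached to the previous one. We order the spheres and construct a height function that decreases linearly along `straight' paths in a sphere. In section 3 we show that annuli are one-dimensional. Roughly, we push points towards the base point and along straight paths at the same time. Nearby points either collide or travel together for a long time, and in the second case the height tells them where to stop.

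In section 4 we check the four conditions and show that balls of $Q$ have dimension at most one in the word metric. Passing from a coned-off graph and its balls to the group is the scheme used by Osin \cite{Os} for relatively hyperbolic groups. We make no attempt to optimize constants.

\section{Descending graphs}
\subsection{Ordering the spheres}
Let $X$ be a connected graph with a base vertex $e$. Put $f(x)=d(e,x)$ and $S_k=f^{-1}(k)$. For $x\in S_k$ with $k>0$, let $D(x)$ be the set of \emph{lower neighbours} of $x$, that is, its neighbours in $S_{k-1}$. An edge, path or clique is \emph{horizontal} if it lies in one sphere. The \emph{horizontal distance} is the path distance in a sphere.

\begin{Def}[Descending graph]
We call $X$ \emph{descending} if the following hold.
\begin{enumerate}
\item Each $D(x)$ is a clique.
\item If $xy$ is a horizontal edge, then $D(x)\cap D(y)\ne\emptyset$.
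\item If $xy$ is a horizontal edge, $u\in D(x)\setminus D(y)$ and $v\in D(y)\setminus D(x)$, then $D(u)\cap D(v)=\emptyset$.
\item For each even $k>0$ there is a family $\mathcal N_k$ of cliques in $S_k$ with two properties. Every set $D(x)\subset S_k$ with at least two elements lies in a member of $\mathcal N_k$. If two different members both contain $u$ and $v$, then $D(u)=D(v)$.
\end{enumerate}
\end{Def}

\begin{Thm}\label{desc}
Descending graphs have Assouad--Nagata dimension at most two, uniformly.
\end{Thm}

The proof ends in section 3. In this section we only use (1)--(3).

Well-order the spheres inductively as follows. Once $S_{k-1}$ is ordered, put $\rho x=\min D(x)$ for $x\in S_k$, and order $S_k$ so that $\rho x<\rho y$ implies $x<y$. We call this a \emph{search order}. Note that $x\le y$ implies $\rho x\le\rho y$. We put $\rho e=e$, and say that the vertices $\rho^jx$, $j\ge0$, lie \emph{below} $x$.

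We write $x\to y$, and call this an \emph{arrow}, if $x\le y$ lie in the same sphere and are equal or adjacent. The next lemma is due to Chepoi \cite{C1} for systolic complexes.

\begin{Lem}\label{dom}
If $x\to y$ in $S_k$ with $k>0$, then $\rho y\in D(x)$.
\end{Lem}
\begin{proof}
We use induction on $k$, the case $k=1$ being clear. Suppose $\rho y\notin D(x)$. Then $\rho x<\rho y$, so $\rho x\notin D(y)$. Take $c\in D(x)\cap D(y)$. By (1) we have $\rho x\to c$ and $\rho y\to c$. By induction $\rho c\in D(\rho x)\cap D(\rho y)$, contrary to (3).
\end{proof}

It follows that $\rho$ sends arrows to arrows, so it does not increase horizontal distances. It also follows that:
\begin{itemize}
\item if $x\to y$ and $x\to z$, then $\rho x,\rho y,\rho z$ lie in the clique $D(x)$;
\item a horizontal clique $K$ satisfies $\rho K\subset D(\min K)$;
\item if $K$ is also finite, then $\rho(\max K)$ is adjacent to all of $K$.
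\end{itemize}

\emph{From now until the proof of Theorem \ref{desc}, $X$ is finite.} We use the lexicographic search order of \cite{RTL}, which was applied to systolic geometry in \cite{CO}. That is, if $D(x)\neq D(y)$, then $x<y$ exactly when the least element of the symmetric difference of $D(x)$ and $D(y)$ belongs to $D(x)$. Ties are broken arbitrarily.

For $x,y$ in the same sphere put
$$\ell(x,y)=\min\{j\ge0\mid \rho^jx=\rho^jy\}.$$
If $x\le y\le z$, then $\ell(x,z)=\max\{\ell(x,y),\ell(y,z)\}$.

\begin{Def}[Straight path]
A \emph{turn} $x\to y\to z$ is \emph{straight} if $\rho z\notin D(x)$. A path $x_0\to x_1\to\dots\to x_p$ is called \emph{monotone}. It is \emph{straight} if its vertices are distinct and all its turns are straight.
\end{Def}

By Lemma \ref{dom}, the vertices of a straight turn are distinct and $x,z$ are not adjacent. If the turn is not straight, then $\rho x,\rho y,\rho z$ lie in the clique $D(x)$, and so $\rho x\to\rho z$.

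\begin{Lem}\label{turn}
Let $x\to y\to z$ be straight.
\begin{enumerate}
\item[(a)] If $\rho x\ne\rho y$, then $\rho x\to\rho y\to\rho z$ is straight, and there is no $w$ with $x\to w$ and $z\to w$.
\item[(b)] $\ell(y,z)\ge\ell(x,y)+2$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) We have $\rho x\in D(x)\setminus D(y)$ and $\rho z\in D(y)\setminus D(x)$. So $D(\rho x)\cap D(\rho z)=\emptyset$ by (3), and in particular $\rho^2z\notin D(\rho x)$. If $w$ existed, $\rho^2w$ would lie in this intersection.

(b) By (a) we may apply a power of $\rho$ and assume $\ell(x,y)=1$. Since $\rho z\in D(y)\setminus D(x)$ and $x<y$, there is $u\in D(x)\setminus D(y)$ with $u<\rho z$. By (3), $\rho u\neq\rho^2z$. Hence $\rho^2y=\rho^2x\le\rho u<\rho^2z$.
\end{proof}

\subsection{A height function}

\begin{Lem}\label{five}
Let $x_0\to\dots\to x_5$ be straight and let $w$ be a horizontal neighbour of $x_0$. Then $\ell(w,x_0)\le\ell(x_0,x_5)$.
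\end{Lem}
\begin{proof}
By Lemma \ref{turn}, $\ell(x_3,x_4)\ge7$, so the turn $\rho^jx_3\to\rho^jx_4\to\rho^jx_5$ is straight for $j\le6$. Suppose $\ell(w,x_0)>\ell(x_0,x_5)$. Then $w$ does not lie between $x_0$ and $x_5$.

\emph{Case 1: $w>x_5$.} If $\rho^ix_i\to\rho^iw$ with $i<5$, then $\rho^{i+1}x_{i+1}$ and $\rho^{i+1}w$ both lie in $D(\rho^ix_i)$. So by induction $\rho^ix_i\to\rho^iw$ for all $i\le5$. Thus $\rho^5x_3$ and $\rho^5x_5$ both have arrows to $\rho^5w$, contrary to Lemma \ref{turn}(a).

\emph{Case 2: $w<x_0$.} If $\rho^iw\to\rho^ix_i$ with $i<5$, then the turn $\rho^iw\to\rho^ix_i\to\rho^ix_{i+1}$ is not straight. This follows from Lemma \ref{turn}(b), since $\ell(w,x_i)>\ell(x_i,x_{i+1})$. So by induction $\rho^iw\to\rho^ix_i$ for all $i\le5$. Thus $\rho^6x_3$ and $\rho^6x_5$ lie in the clique $D(\rho^5w)$, although they are the ends of a straight turn.
\end{proof}

\begin{Prop}\label{height}
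There is a function $H:X\to\mathbb Z$ that changes by at most one along horizontal edges and satisfies
$$H(x_p)\le H(x_0)-p/5+2$$
for every straight path $x_0\to\dots\to x_p$.
\end{Prop}
\begin{proof}
Let $\ell(v)$ be the maximum of $1$ and the numbers $\ell(v,w)$, where $w$ is a horizontal neighbour of $v$. Put $Jv=\rho^{\ell(v)}v$, and let $H(v)$ be the least $i$ with $J^iv=e$.

If $u=\rho^jv$, then $Ju$ lies below $Jv$. This is clear if $j=0$ or $j\ge\ell(v)$. Otherwise take a neighbour $w$ with $\ell(v,w)=\ell(v)$. Then $\rho^jw$ is a horizontal neighbour of $u$, and so $\ell(u)\ge\ell(v)-j$. It follows that $H(u)\le H(v)$ whenever $u$ lies below $v$.

If $vw$ is a horizontal edge, then $Jv$ lies below $w$. So $H(v)\le H(Jv)+1\le H(w)+1$.

Given a straight path, put $\ell_i=\ell(x_0,x_i)$ and $z_i=\rho^{\ell_i}x_0=\rho^{\ell_i}x_i$. By Lemma \ref{turn}, $\ell_i=\ell(x_{i-1},x_i)$ is strictly increasing, and $\rho^{\ell_i}$ maps $x_i\to\dots\to x_p$ to a straight path starting at $z_i$. For $i+5\le p$, Lemma \ref{five} gives $\ell(z_i)\le\ell_{i+5}-\ell_i$. So $z_{i+5}$ lies below $Jz_i$, and $H(z_{i+5})\le H(z_i)-1$. Finally $Jx_p$ lies below $z_p$. Hence
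$$H(x_p)\le H(z_p)+1\le H(x_0)-\lfloor p/5\rfloor+1.\qedhere$$
\end{proof}

\section{Asymptotic dimension of descending graphs}
\subsection{Nodes}
Let $X$ be a finite descending graph and fix an even number $b\ge4$. If $f(x)\ge b-3$, the \emph{trace} $\bar x$ is the vertex of $S_{b-3}$ below $x$. An arrow $x\to y$ is \emph{essential} if $\bar x\ne\bar y$. Suppose that $x\to y\to z$ is straight and $x\to y$ is essential. By Lemma \ref{turn}, $y\to z$ is essential too, and the images of the turn stay straight down to $S_{b-3}$.

A \emph{node} is a member of $\mathcal N_i$, for an even $i\ge b-2$, that contains an essential arrow. The ends of such an arrow have different images under $\rho$, so by (4) it lies in only one node.

Let $K\subset S_j$ be a clique containing an essential arrow, and let $i$ be even with $b-2\le i<j$. Then $\rho^{j-i}K$ lies in some $D(x)$, and hence in a unique node $K[i]$, the \emph{projection} of $K$. It is determined by any one essential arrow of $K$. So \emph{cliques that share an essential arrow have the same projections}, and $K$, $\rho K$, $K[i]$ have the same projections to lower spheres. For a node $K\subset S_j$ with $j\ge b$ we put
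$$K[j]=K,\qquad K\dn=K[j-2],\qquad H(K)=\min\{H(\bar x)\mid x\in K\}.$$
Note that $H(K)\le H(\bar x)\le H(K)+1$ for $x\in K$.

For nodes $K,K'\subset S_j$ with $j\ge b$, write $K\rhd K'$ if there is a straight turn $x\to y\to z$ with $x\to y$ essential, $x,y\in K$ and $y,z\in K'$. In that case $K[i]\rhd K'[i]$ for even $i$ with $b\le i\le j$. Also $K\dn\ne(K')\dn$, because $\rho^2x$ and $\rho^2z$ are distinct and not adjacent.

\begin{Lem}\label{nodes}
\begin{enumerate}
\item[(a)] If $K\rhd K'$ and $K\rhd K''$, then $(K')\dn=(K'')\dn$.
\item[(b)] If $K_0\rhd K_1\rhd\dots\rhd K_p$, then $H(K_p)\le H(K_0)-p/5+4$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let the turn $x\to y\to z$ witness $K\rhd K'$. We first claim that $\bar y$ is the largest trace of a vertex of $K$. If $w\in K$ and $\bar w>\bar y$, then the clique $D(y)$ shares the essential arrow $\rho y\to\rho w$ with $\rho K$. It also shares $\rho y\to\rho z$ with $\rho K'$. So $K\dn=(K')\dn$, a contradiction.

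(a) Let $x'\to y'\to z'$ witness $K\rhd K''$. By the claim $y$ and $y'$ have the same trace, and by symmetry we may assume $y\to y'$. Then $D(y)$ contains the essential arrows $\rho y\to\rho z$ and $\rho y'\to\rho z$. Therefore $\rho^2y'\to\rho^2z$ lies in $(K')\dn$. The clique $D(\rho y')$ contains this arrow and also $\rho^2y'\to\rho^2z'$. So the node containing $D(\rho y')$ equals both $(K')\dn$ and $(K'')\dn$.

(b) Assume $p\ge1$, and let $x_i\to y_i\to z_i$ witness $K_{i-1}\rhd K_i$. By the claim $\bar y_i<\bar z_i\le\bar y_{i+1}$, so $y_i\to y_{i+1}$ is an essential arrow of $K_i$. If a turn $y_{i-1}\to y_i\to y_{i+1}$ were not straight, then $D(y_{i-1})$ would share essential arrows with $\rho K_{i-1}$ and $\rho K_i$, giving $K_{i-1}\dn=K_i\dn$. So $y_1\to\dots\to y_p$ is straight, and so is its trace. Now apply Proposition \ref{height}.
\end{proof}

We can therefore define a flow on the nodes in the spheres $S_j$, $j\ge b+2$:
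$$\sigma K=\begin{cases}(K')\dn&\text{if $K\rhd K'$ for some node $K'$,}\\ K\dn&\text{if there is no such $K'$.}\end{cases}$$
Fix $T\ge1$ and put $m=b+2T$. The \emph{itinerary} of a node $K\subset S_m$ is the sequence $K_j=(\sigma^jK)[b]$, $0\le j\le T$. For each $j<T$, either $K_j=K_{j+1}$ or $K_j\rhd K_{j+1}$. For an integer $a$, let $\Psi_a(K)$ be the first term of the itinerary on which $H\le a$. If there is no such term, let $\Psi_a(K)=K_T$.

\begin{Lem}\label{flow}
Let $K\rhd K'$ be nodes in $S_m$, and suppose
$$H(K[b])-T/5+4\le a<H(K[b]).$$
Then $\Psi_a(K)=\Psi_a(K')$.
\end{Lem}
\begin{proof}
Suppose $j<T$ and $\sigma^jK\rhd\sigma^jK'$. Then $\sigma^{j+1}K=(\sigma^jK')\dn$, so $K_{j+1}=K'_j$. Moreover either $\sigma^{j+1}K=\sigma^{j+1}K'$ or $\sigma^{j+1}K\rhd\sigma^{j+1}K'$.

If the two orbits meet by time $T$, then up to repetitions the itinerary of $K$ is $K_0$ followed by the itinerary of $K'$. As $H(K_0)>a$, the conclusion follows.

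If they do not meet, then $K_{j+1}=K'_j$ for all $j<T$, and $K_0\rhd\dots\rhd K_T$. Lemma \ref{nodes}(b) gives $H(K_T)\le a<H(K_0)$. So both itineraries have a term with $H\le a$, and the first such term is the same.
\end{proof}

\subsection{Annuli are one-dimensional}
The following is the main step.

\begin{Prop}\label{sphere}
Let $X$ be a finite descending graph, and let $r\ge1$ and $k\ge400r$ be integers. The vertices of $S_k$ can be labelled so that:
\begin{itemize}
\item vertices with the same label are at distance at most $1000r$ in $X$;
\item a set $B\subset S_k$ of horizontal diameter at most $r$ carries at most two labels.
\end{itemize}
\end{Prop}
\begin{proof}
Choose an even $m$ with $k-20r\le m<k-18r$. Put $T=140r$ and $b=m-2T$. For $w\in S_k$ and $i=1,2,3$, let $M_i(w)$ be the largest vertex within horizontal distance $ir$ of $w$.

\emph{Monotone paths.} Let $v_0,\dots,v_l$ be a horizontal path that ends at its largest vertex. If it is not monotone, take the last $i$ with $v_{i-1}>v_i$. Then $v_i\to v_{i-1}$ and $v_i\to v_{i+1}$, so we can apply $\rho$ and delete $\rho v_i$. Repeating this, we find a monotone path of length at most $l$ from $\rho^lv_0$ to $\rho^lv_l$, whose vertices lie below the $v_i$.

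In particular there is a monotone path $P_w$ of length at most $4r$ from $\rho^{4r}M_1(w)$ to $\rho^{4r}M_3(w)$. Its vertices lie below vertices within horizontal distance $3r$ of $w$.

\emph{The labels.} Let $t(w)$ be the trace of $M_2(w)$, and put
$$a(w)=6r\lfloor H(t(w))/6r\rfloor-10r.$$
Call $w$ \emph{quiet} if $M_1(w)$ and $M_3(w)$ have the same trace. A quiet vertex gets the label $t(w)$. If $w$ is not quiet, choose an essential arrow $\alpha_w$ on $P_w$, and give $w$ the label $\Psi_{a(w)}(\alpha_w[m])$.

Consecutive terms of an itinerary intersect. So the label of $w$, which is a vertex or a clique, lies within $3r+300r+T+1\le450r$ of $w$. This proves the first assertion.

Now fix $B$ and a vertex $o\in B$. For $w\in B$ we have $|H(t(w))-H(\bar o)|\le3r$. So $a(w)$ takes at most two values on $B$, and
$$H(\bar o)-19r\le a(w)\le H(\bar o)-7r.$$

\emph{Claim. Two vertices of $B$ that are not quiet and have the same value $a(w)=a$ have the same label.}

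Call an essential arrow $\alpha$ in $S_j$, $m<j\le k$, \emph{close} if its ends lie below vertices of $S_k$ within horizontal distance $4r$ of $o$. For such $\alpha$ put $\psi(\alpha)=\Psi_a(\alpha[m])$. We have
$$H(\bar o)-5r\le H(\alpha[b])\le H(\bar o)+4r,$$
so $a$ satisfies the inequalities of Lemma \ref{flow} for $K=\alpha[m]$. This gives two rules for close arrows.
\begin{enumerate}
\item[(i)] $\psi(\rho\alpha)=\psi(\alpha)$, and arrows in a common clique have the same value of $\psi$.
\item[(ii)] Arrows $x\to y$ and $y\to z$ have the same value of $\psi$.
\end{enumerate}
Rule (i) holds because the projections agree. Rule (ii) follows from Lemma \ref{flow} if the turn is straight, and otherwise from (i) after applying $\rho$.

For $w\in B$, there is a monotone path of length at most $2r$ from $\rho^{4r}o$ to $\rho^{4r}M_1(w)$, constructed as above. Follow it by $P_w$ to get a monotone path $P'_w$ of length at most $6r$ in $S_{k-4r}$. All its essential arrows are close. The claim follows from the two statements below. Their proofs apply $\rho$ at most $12r+1$ times, so they take place above $S_m$.

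First, \emph{all essential arrows of $P'_w$ have the same value of $\psi$.} Consider a turn $x\to y\to z$ whose first arrow is essential. If the second is essential, use (ii). If not, the turn is not straight. Then $\rho x\to\rho z$ is essential, and has the same value as $x\to y$ by (i). Apply $\rho$ to the path, delete $\rho y$, and continue.

Second, \emph{the first essential arrows of two paths $P'_v$, $P'_w$ have the same value of $\psi$.} Consider monotone paths $x_0\to\dots\to x_{p+1}$ and $y_0\to\dots\to y_{q+1}$ with $x_0=y_0$, in each of which only the last arrow is essential. We use induction on $p+q$. The vertices $\rho x_0,\rho x_1,\rho y_1$ lie in the clique $D(x_0)$, so (i) settles the case $p=q=0$. Otherwise we may assume, by symmetry, that $p\ge1$ and $x_1\le y_1$. Pass to the paths
$$\rho x_1\to\rho x_2\to\dots\to\rho x_{p+1},\qquad \rho x_1\to\rho y_1\to\dots\to\rho y_{q+1}.$$
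By (i) the values of $\psi$ on the last arrows are unchanged, and $p+q$ has dropped by one. This proves the claim.

If $B$ has no quiet vertex, the claim shows that it carries at most two labels. Suppose $v\in B$ is quiet. For every $w\in B$ we have $M_1(v)\le M_2(w)\le M_3(v)$, so $t(w)=t(v)$ and $a(w)=a(v)$. Then the quiet vertices of $B$ share one label, and the remaining vertices share another.
\end{proof}

To reassemble the annuli we use the following form of the Hurewicz theorem of \cite{BDLM}. A family of sets is \emph{$s$-disjoint} if distinct members are at distance at least $s$.

\begin{Thm}[{\cite[Theorem 1 and Proposition 1]{JL}}]\label{hur}
Let $f:Z\to\mathbb R$ be $1$-Lipschitz. Suppose that for all $t\in\mathbb R$ and $s>0$, the set $f^{-1}([t,t+s))$ has a cover of $s$-multiplicity at most two by sets of diameter at most $cs$. Then for every $s>0$, $Z$ is covered by three $s$-disjoint families of sets of diameter at most $c's$, where $c'$ depends only on $c$.
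\end{Thm}

\begin{proof}[Proof of Theorem \ref{desc}]
Suppose first that $X$ is finite, and let $A=f^{-1}([t,t+s))$. If $s<1$, cover $A$ by points. Otherwise put $r=\lceil2s\rceil$ and $k=\lceil t\rceil-r$. If $k<400r$, then $A$ itself has diameter at most $10^4s$.

If $k\ge400r$, send each vertex $v$ with $f(v)\ge k$ to the vertex of $S_k$ below it. By (1) and Lemma \ref{dom}, adjacent vertices go to equal or adjacent vertices. Two points of $A$ in an $s$-ball are joined by a path of length at most $r$ on which $f\ge k$. So their images are at horizontal distance at most $r$. Pulling back the labels of Proposition \ref{sphere}, we get a cover of $A$ of $s$-multiplicity at most two by sets of diameter at most $10^4s$. Thus Theorem \ref{hur} applies with a universal constant.

Now let $X$ be arbitrary and let $F\subset X$ be finite. Add to $F$ a geodesic between each pair of its points. Then, going down one sphere at a time, add a lower neighbour for each vertex and a common lower neighbour for each horizontal edge. The resulting finite induced subgraph contains $F$ isometrically, and it is descending: intersect the sets $D(x)$ and the members of $\mathcal N_k$ with it.

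So $F$ has a $3$-colouring in which no monochromatic sequence with steps shorter than $s$ joins two points more than $c's$ apart. By compactness, $X$ has such a colouring too. Hence $\AN X\le2$, with a universal constant.
\end{proof}

\section{Asymptotic dimension of small cancellation groups}
\subsection{Coned-off graphs are descending}
Consider a $C(6)$ or $C(4)$--$T(4)$ presentation in which every generator occurs in a relator. Let $\Gamma$ be its Cayley graph, viewed as a $1$-complex. Let $W$ be the graph whose vertices are the faces, with two faces adjacent if they intersect. We use the following known facts. See \cite{W} and \cite[\S\S6--7]{OP} for $C(6)$, and \cite{Ho,Ba} for $C(4)$--$T(4)$.
\begin{enumerate}
\item[(F1)] Faces are embedded circles. The intersection of two distinct faces is empty, a vertex or an arc.
\item[(F2)] In the case $C(6)$, finitely many pairwise intersecting faces have a common vertex, and $W$ is the $1$-skeleton of a systolic complex.
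\item[(F3)] In the case $C(4)$--$T(4)$, $Q$ is the $1$-skeleton of a quadric complex. Hence it has no induced $6$-cycle, and any three vertices have a median, that is, a vertex on a geodesic between each two of them.
\end{enumerate}
We call a subarc of a face a \emph{piece} if it lies in another face. No face is covered by five pieces in the first case, or by three pieces in the second.

Fix a face $e$. The \emph{level} of a face is its distance from $e$ in $W$. Let $B_k\subset\Gamma$ be the union of the faces of level at most $k$.

In the case $C(6)$, put $X=W$. In the case $C(4)$--$T(4)$, obtain $X$ from $Q$, based at $e$, by joining any two lower neighbours of a common vertex. This does not change distances to $e$. So in this case $S_{2k}$ consists of the faces of level $k$, and $S_{2k+1}$ of the vertices in $B_k\setminus B_{k-1}$. In both cases $X$ is quasi-isometric to $Q$ with universal constants.

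\begin{Lem}\label{axioms}
Conditions (1)--(3) hold for $X$. They also hold for the $1$-skeleton of any systolic complex, with any base vertex.
\end{Lem}
\begin{proof}
For systolic complexes, (1) and (2) are standard, as is the absence of induced cycles of length four or five \cite{C2,JS}. Suppose that in (3) there is $c\in D(u)\cap D(v)$. Then either $x,y,v,u$ or $x,y,v,c,u$ is an induced cycle, which is impossible.

In the case $C(4)$--$T(4)$, (1) holds by construction. A median of $x,y,e$ gives (2). For (3), take $z$ with $x,y\in D(z)$. If $c\in D(u)\cap D(v)$, then $z,x,u,c,v,y$ is an induced $6$-cycle in $Q$.
\end{proof}

Fix a search order on $X$. Recall that Lemma \ref{dom} does not require $X$ to be finite.

\begin{Lem}\label{inner}
Let $F$ be a face of level $k>0$ and put $I_F=F\cap B_{k-1}$.
\begin{enumerate}
\item[(a)] $I_F$ is a vertex or an arc. It is the union of at most two pieces in the case $C(6)$, and it is the intersection of $F$ with one face in the case $C(4)$--$T(4)$.
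\item[(b)] If another face $F'$ of level $k$ meets $F$, then $F\cap F'$ meets $I_F$.
\end{enumerate}
\end{Lem}
\begin{proof}
\emph{Case $C(6)$.} There are finitely many different sets $F\cap E$ with $E\in D(F)$. By (1) and (F2) they have a common vertex. So their union $I_F$ is the union of two of them, and it is not all of $F$. For (b), apply (F2) to $F$, $F'$ and a common lower neighbour.

\emph{Case $C(4)$--$T(4)$.} The vertices of $I_F$ form the finite clique $D(F)$. By Lemma \ref{dom} they all lie in one face $E$ of level $k-1$. An edge of $I_F$ outside $F\cap E$ would be the whole complement of $F\cap E$ in $F$, and then two pieces would cover $F$. So $I_F=F\cap E$. For (b), if $F\cap F'$ has a vertex outside $B_{k-1}$, then $F$ and $F'$ are adjacent in $X$, and (2) applies.
\end{proof}

Let $O_F$ be the open arc $F\setminus I_F$. By (F1) and Lemma \ref{inner}, another face of level $k$ can meet $O_F$ only in an initial segment, a terminal segment, or both. The longest such initial and terminal segments, together with their ends in $I_F$, are the two \emph{legs} of $F$. A leg may be a single vertex. Each leg lies in one other face, so $I_F$ and the legs do not cover $F$. What remains is an open arc, the \emph{top} of $F$. It meets no other face of level at most $k$.

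Suppose that a vertex $v\notin B_{k-1}$ lies in two faces of level $k$. Their intersection is an arc that avoids both tops and meets $B_{k-1}$. So $v$ lies on a leg of each face, and \emph{the two legs coincide from $v$ down to $B_{k-1}$}.

\begin{Prop}\label{isdesc}
$X$ is descending.
\end{Prop}
\begin{proof}
It remains to check (4), and it suffices to do so for the spheres made of faces. Fix a level $k>0$. For an edge $\varepsilon$ of $\Gamma$, let $K_\varepsilon$ be the set of faces of level $k$ that have $\varepsilon$ as the bottom edge of a leg. These faces share a vertex outside $B_{k-1}$, so $K_\varepsilon$ is a clique of $X$.

Suppose $D(x)$ consists of at least two faces of level $k$. They share a vertex outside $B_{k-1}$. In the case $C(4)$--$T(4)$ this vertex is $x$, and in the case $C(6)$ it is the vertex of the face $x$ found in Lemma \ref{inner}. Their legs coincide from this vertex down, so $D(x)$ lies in some $K_\varepsilon$.

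Suppose that distinct faces $F,F'$ lie in both $K_\varepsilon$ and $K_{\varepsilon'}$, with $\varepsilon\neq\varepsilon'$. The arc $F\cap F'$ contains $\varepsilon$ and $\varepsilon'$ and avoids both tops. So its part between these edges equals both $I_F$ and $I_{F'}$. Hence $D(F)=D(F')$.
\end{proof}

\subsection{Balls are one-dimensional}
We now assume that $S$ is finite. A word that occurs in a relator and is not a piece determines that relator up to cyclic permutation and inversion. There are finitely many words of each length. So for every $n$ there is $N(n)$ such that
\begin{equation}\tag{$*$}
\text{in a face longer than $N(n)$, every arc of length at most $n$ is a piece.}
\end{equation}

\begin{Lem}\label{undist}
For all $k$ and $s$ there is $s'$ such that two vertices of $B_k$ at distance at most $s$ in $\Gamma$ are at distance at most $s'$ in the path metric of $B_k$.
\end{Lem}
\begin{proof}
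Every edge lies in a face, so a path of length at most $s$ starting in $B_k$ lies in $B_{k+s}$. It therefore suffices to replace a reduced path $\gamma$ of length at most $s$ in $B_j$, with ends in $B_{j-1}$, by a path of bounded length in $B_{j-1}$.

A vertex on a leg has a well-defined \emph{root} in $B_{j-1}$, and a \emph{depth}, its distance from the root along the leg. A vertex of $B_{j-1}$ is its own root. The path $\gamma$ is made of edges of $B_{j-1}$, edges of legs, and complete crossings of tops. An edge of $B_{j-1}$ moves the root by one. An edge of a leg keeps the root and changes the depth by one.

Suppose $\gamma$ crosses the top of $F$, starting at depth $h$. Then the top and one leg form an arc of length at most $h+s$. This arc is not a piece, since together with $I_F$ and the other leg it covers $F$. So $F$ has length at most $N(h+s)$. This number bounds both the new depth and the distance that the root moves along $I_F$. There are at most $s$ steps, so the total motion of the root is bounded in terms of $s$.
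\end{proof}

\begin{Prop}\label{balls}
For every $k$, the set $B_k$ has asymptotic dimension at most one in the word metric.
\end{Prop}
\begin{proof}
We use induction on $k$, the set $B_0$ being finite. By Lemma \ref{undist} we may work in the path metric of $B_k$, and $B_{k-1}$ has asymptotic dimension at most one in this metric.

\emph{Long private arcs.} For a face $F$ of level $k$, let $A_F$ be the part of $O_F$ that lies in no earlier face of level $k$ in the search order. This is an open arc containing the top. The arcs $A_F$ partition the edges of $B_k$ outside $B_{k-1}$.

We claim that the closure of $A_F$ is not a piece. In the case $C(6)$, the rest of $F$ is covered by four pieces. In the case $C(4)$--$T(4)$, an earlier face that meets $O_F$ is adjacent to $F$ in $X$, so by Lemma \ref{dom} it contains the vertex $\rho F\in I_F$. The rest of $F$ is then a union of pieces through one vertex, hence a union of two pieces. The claim follows in both cases. By $(*)$, if $F$ is longer than $N(n)$, then $A_F$ has more than $n$ edges.

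\emph{Sparse cuts.} Fix an integer $s\ge1$. Let $\Delta$ bound the number of edges of $\Gamma$ within distance $20s$ of a given edge, and put $N=N(2\Delta)$. Haxell's theorem \cite{Hx} states that if the vertices of a finite graph of maximum degree at most $\Delta$ are partitioned into sets of size at least $2\Delta$, then some independent set meets each of them. By this theorem and compactness, we can choose a \emph{cut edge} in $A_F$ for every face $F$ of level $k$ longer than $N$, so that any two cut edges are more than $20s$ apart.

Let $Y$ be the subgraph of $B_k$ spanned by the vertices at distance more than $N$ from $B_{k-1}$, with the cut edges removed. Then $Y$ is a forest. Indeed, given an embedded cycle in $Y$, take the last $F$ for which $A_F$ contains an edge of the cycle. The vertices of $A_F$ lie in no earlier face, so the cycle contains all of $A_F$. But $F$ meets both $Y$ and $B_{k-1}$, so it is longer than $N$, and $A_F$ contains a cut edge.

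\emph{The cover.} Say that a $2$-colouring is \emph{$(s,D)$-good} if every monochromatic sequence with steps at most $s$ has diameter at most $D$. It suffices to find an $(s,D)$-good colouring of the vertices of $B_k$ for some $D$. We use the usual union rule: an $(s,D)$-good colouring of one set and a $(D+2s,D')$-good colouring of a disjoint set combine to an $(s,D'+2D+2s)$-good colouring of their union.

Let $Z_3$ be the set of vertices within $N+s$ of $B_{k-1}$. Let $Z_2$ consist of the remaining vertices within $s$ of a cut edge, and let $Z_1$ be the rest.

Two points of $Z_1$ at distance at most $s$ are joined by a geodesic in $Y$. Colouring each tree of $Y$ by alternate annuli of width $s$ therefore gives an $(s,10s)$-good colouring of $Z_1$. The set $Z_2$ is a union of sets of diameter at most $2s+1$ that are more than $18s$ apart, so any colouring of it is $(12s,2s+1)$-good. Hence $Z_1\cup Z_2$ has an $(s,D)$-good colouring for some $D$. Finally $\asdim Z_3\le1$, so $Z_3$ has a $(D+2s,D')$-good colouring for some $D'$. Apply the union rule once more.
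\end{proof}

\subsection{Proof of Theorems \ref{main}, \ref{coned} and \ref{flat}}

\begin{proof}[Proof of Theorem \ref{coned}]
The graph $Q$ is uniformly quasi-isometric to $X$. Apply Proposition \ref{isdesc} and Theorem \ref{desc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Choose any base vertex. Conditions (1)--(3) hold by Lemma \ref{axioms}. Each $D(x)$ is a clique that spans a path, so it has at most two elements. Then (4) holds with $\mathcal N_k$ the family of two-element sets $D(x)\subset S_k$, and Theorem \ref{desc} applies.

The second statement follows from the first exactly as in \cite{B2}. The Cayley graph is quasi-isometric to the thickening of the Cayley complex, which is a systolic complex with almost flat intervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A classical presentation is a graphical one whose relators are cycles, so the case $C(3)$--$T(6)$ follows from Theorem \ref{flat}. Consider the other two cases. If $R$ is finite, then $\Gamma$ is quasi-isometric to $Q$, and Theorem \ref{coned} gives $\AN G\le2$.

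In general we use \cite[Theorem 2]{BD}. It states that if a finitely generated group $G$ acts by isometries on a geodesic space $Z$, and the sets $\{g\mid d(gz,z)\le k\}$ all have asymptotic dimension at most $n$ for some $z\in Z$, then $\asdim G\le\asdim Z+n$. Take $Z=Q$ and let $z$ be a vertex of the face $e$. The $k$-th of these sets is identified with a subset of $B_k$. Theorem \ref{coned} and Proposition \ref{balls} give $\asdim G\le2+1$.
\end{proof}

\section{Questions and remarks}
For infinite presentations our argument adds the dimension of the balls to that of the coned-off graph. Sledd's theorem suggests that this is wasteful.

\begin{Qu}
Does every finitely generated $C(6)$ or $C(4)$--$T(4)$ group have asymptotic dimension at most two?
\end{Qu}

The function $N(n)$ in $(*)$ may grow arbitrarily fast, so the covers we construct for infinite presentations have no linear control.

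\begin{Qu}
Is there a finitely generated $C(6)$ or $C(4)$--$T(4)$ group of infinite Assouad--Nagata dimension?
\end{Qu}

By \cite{O}, Theorem \ref{main} fails for infinite graphical $C(6)$ presentations. Our proof uses that faces are circles in two places. A face has only two legs, which gives condition (4). Also, removing one edge from a face leaves a tree, which gives Proposition \ref{balls}.

\end{document}
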